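\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\New}{New}
\DeclareMathOperator{\Lost}{Lost}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Random Cayley Graphs of Alternating Groups]
{Galois Closures of Random Covers: Boundedly Many Random Elements Make the Alternating Group an Expander}
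\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The relativized Alon conjecture concerns independent random permutations of $n$ points in the standard representation of $S_n$. The Galois closure of a random cover involves all irreducible representations at once, and there even the existence of a spectral gap has been an open problem.

We prove that there are absolute constants $k_0$ and $\epsilon_0>0$ such that, for each fixed $k\ge k_0$, the average of $k$ random permutations has norm at most $1-\epsilon_0$ in every irreducible representation of dimension greater than one, with probability tending to one. Hence random Cayley graphs of the alternating groups, of any sufficiently large fixed even degree, are expanders.

The main new tool is a comparison of two generating sets that differ in few values. We show that they cannot both have a small, almost invariant set.
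\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The purpose of this article is to prove that a bounded number of random even permutations generate an expanding Cayley graph of the alternating group $A_n$.

Alon conjectured \cite{Alo}, and Friedman proved \cite{Fri08}, that a random $d$-regular graph has second eigenvalue at most $2\sqrt{d-1}+o(1)$. The relative form of the conjecture \cite{Fri03} makes the corresponding prediction for the new eigenvalues of a random degree $n$ cover of a fixed graph $B$. It was settled for regular $B$ by Friedman and Kohler, in the work of which \cite{FK} is a part, and by Bordenave \cite{Bor}; Bordenave and Collins \cite{BC} settled it for all $B$. A random cover is given by one random permutation for each edge of $B$, and its new eigenvalues are those of the standard representation of $S_n$. The same permutations define a Galois cover of degree $n!$, whose spectrum involves every irreducible representation. When $B$ has one vertex, this cover is a random Cayley graph.

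Whether such Cayley graphs have a spectral gap that is uniform in $n$ is a well-known question; see \cite{Kas,Lub}. Dixon \cite{Dix} showed that two random elements generate $A_n$, and Alon and Roichman \cite{AR} showed that $O(\log|G|)$ random elements make any finite group $G$ an expander. Kassabov \cite{Kas} constructed special generating sets of bounded size for which the $A_n$ are expanders. For two random generators, Helfgott, Seress and Zuk \cite{HSZ} bounded the diameter by $n^2(\log n)^{O(1)}$ and the mixing time by $n^3(\log n)^{O(1)}$. The action of random permutations on $t$-tuples was shown to be expanding for fixed $t$ in \cite{FJRST}; the sharp bound is proven in \cite{CGTV} for fixed $t$, and by Cassidy \cite{Cas} for $t$ up to a small power of $n$. For groups of Lie type of bounded rank the question has a positive answer \cite{BG,BGGT}; see also \cite{BB,Sab}. Those proofs use the fact that all nontrivial representations have dimension at least a fixed power of $|G|$, which is far from true for $A_n$. As far as we know, no number of random generators independent of $n$ was known to suffice for $A_n$.

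Our main result is that there are absolute constants $k_0$ and $\epsilon_0>0$ such that, for fixed $k\ge k_0$ and random $g_1,\ldots,g_k\in S_n$,
$$
\max_{\dim\pi>1}\ \Bigl\|\frac1k\sum_{i=1}^k\pi(g_i)\Bigr\|\le 1-\epsilon_0
$$
with probability tending to one, where $\pi$ ranges over the irreducible representations. We do not reach $k=2$, and we do not obtain Alon's bound in place of $1-\epsilon_0$.

The difficulty is one of length. A trace method for $\pi$ needs words of length about $\log\dim\pi$, which can be of order $n\log n$. Expansions in $1/n$ such as those of \cite{FK} are valid only up to length about $n^{1/2}$. We get past this by comparing two generating sets $(\y,x)$ and $(\y,x')$, where $x^{-1}x'$ moves few points. If each has a small, almost invariant set of tuples, then the product of the two sets is almost invariant under the joint action. The relative position of two tuples is preserved by $\y$, and is changed by $(x,x')$ through a conjugate of $x^{-1}x'$. We show that these conjugates produce more relative positions than a small set can hold. Hence one of the two generating sets has no such set, and so almost no choice of $x$ has one.

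Several of our ingredients come from earlier work. Conjugating a permutation of small support by highly transitive words is an idea of Kassabov's proof \cite{Kas}, where the generators are designed to supply such a permutation. The counting of coincidences goes back to Broder and Shamir \cite{BS}, and it is combined with character bounds in \cite{EJ}. Our last step is a variant of the proof of the Alon--Roichman theorem in \cite{LR}; compare Sabatini's theorem on quasirandom groups \cite{Sab}.

Section~\ref{se_defs} fixes our terminology, Section~\ref{se_main} states the main theorems, and Section~\ref{se_lit} lists the results that we quote. In Section~\ref{se_strategy} we divide the proof into four theorems. After some lemmas in Section~\ref{se_lemmas}, we prove these four theorems in Sections~\ref{se_flat}--\ref{se_small}. The main theorems are deduced in Section~\ref{se_finish}.

\section{Review of Definitions and Notation}\label{se_defs}

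\subsection{Conventions}

We write $[n]=\{1,\ldots,n\}$ and $(n)_t=n(n-1)\cdots(n-t+1)$. For $g\in S_n$, $\fix(g)$ is the number of points that $g$ fixes and $\supp(g)$ is the set of points that it moves. We let $X_t$ be the $S_n$-set of $t$-tuples $T=(T_1,\ldots,T_t)$ of distinct elements of $[n]$, and we write $v\in T$ if $v$ is an entry of $T$. Representations are unitary, and we set
$$
t_*=\lfloor n^{1/10}\rfloor .
$$

An event holds \emph{asymptotically almost surely (a.a.s.)} if its probability tends to $1$ as $n\to\infty$. The phrase ``a.a.s., for all $t$'' refers to a single event. Constants never depend on $n$ or $t$, and \emph{we always assume that $n$ is sufficiently large in terms of the constants}.

\subsection{Random Covers and Their Galois Closures}

Let $B$ be a finite connected graph, in which multiple edges and loops are allowed. Each edge gives two directed edges $e,\bar e$, and $e$ runs from $e^-$ to $e^+$. As in \cite{FK}, the \emph{order} of $B$ is $\ord(B)=|E_B|-|V_B|$, and $\lambda_1(B)$ is its largest adjacency eigenvalue.

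In the \emph{permutation model} one chooses $\sigma(e)\in S_n$ uniformly, independently for different edges, with $\sigma(\bar e)=\sigma(e)^{-1}$. Each $S_n$-set $\Omega$ then gives a cover of $B$ with vertex set $V_B\times\Omega$, in which $(e^-,\xi)$ is joined to $(e^+,\sigma(e)\xi)$. The usual random cover has $\Omega=[n]$, and we call the cover with $\Omega=S_n$ its \emph{Galois closure}. The spectrum of the Galois closure is the union, over the irreducible representations $\pi$, of the spectra of the self-adjoint operators
$$
(A_\pi f)(v)=\sum_{e^+=v}\pi(\sigma(e))f(e^-),
$$
which act on functions from $V_B$ to the space of $\pi$.

\subsection{Lists, Walks, and Boundaries}

A \emph{list of length $k$} is an element $\y=(y_1,\ldots,y_k)$ of $S_n^k$, and a \emph{random list} is a uniformly chosen one. Let $\mu=\mu_\y$ be the law of an element that is the identity with probability $1/2$, and is otherwise one of $y_1^{\pm1},\ldots,y_k^{\pm1}$, chosen uniformly. We write $u\sim\mu^R$ if $u$ is a product of $R$ independent samples of $\mu$; then $u^{-1}\sim\mu^R$ as well. In any representation, $\mu$ acts as a self-adjoint operator $M$ with $0\le M\le I$ and
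\begin{equation}\label{eq_energy}
\langle (I-M)v,v\rangle=\frac1{4k}\sum_{i=1}^k\|y_iv-v\|^2 .
\end{equation}
If $\Omega$ is a finite $S_n$-set, then on $\ell^2(\Omega)$ the matrix $M^R$ is symmetric, and its $(\xi,\xi')$ entry is the probability that $u\xi=\xi'$ for $u\sim\mu^R$.

The \emph{boundary} of a set $F\subset\Omega$ is the number
$$
\partial_\y F=\sum_{i=1}^k|y_iF\setminus F| .
$$
By \eqref{eq_energy} we have $\langle(I-M)1_F,1_F\rangle\le\partial_\y F$. For a function $f\ge0$ on $\Omega$ we have the coarea formula
\begin{equation}\label{eq_coarea}
\sum_{i=1}^k\|y_if-f\|_1=2\int_0^\infty\partial_\y\{f>a\}\,da .
\end{equation}

\subsection{Properties of Lists}

\begin{definition}
We say that a list $\y$
\begin{enumerate}
\item \emph{has a gap on} a representation $\pi$ if $\sum_i\|\pi(y_i)v-v\|^2\ge\|v\|^2$ for all $v$;
\item is \emph{mixing} if it has a gap on every irreducible $\pi$ with $1<\dim\pi\le n^{t_*}$;
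\item is \emph{$(t,L,\epsilon)$-expanding} if $\partial_\y F\ge\epsilon|F|$ for all $F\subset X_t$ with $|F|\le e^L$;
\item is \emph{$(t,\beta)$-flat} if the trace of $M^{\lceil t\log n\rceil}$ on $\ell^2(X_t)$ is at most $n^{(1-\beta)t}$.
\end{enumerate}
Here, and everywhere below, $\beta,\epsilon\in(0,1]$.
\end{definition}

The first three properties persist when elements are appended to the list. We use this fact without further comment.

\section{The Main Theorems}\label{se_main}

\begin{theorem}\label{th_main}
There are absolute constants $k_0$ and $\epsilon_0>0$ with the following property. Fix $k\ge k_0$, and let $g_1,\ldots,g_k$ be independent, uniformly random elements of $S_n$. Then a.a.s.\ every irreducible representation $\pi$ of $S_n$ with $\dim\pi>1$ satisfies
$$
\Bigl\|\frac1k\sum_{i=1}^k\pi(g_i)\Bigr\|\le1-\epsilon_0 .
$$
\end{theorem}

\begin{corollary}\label{co_cayley}
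Fix $k\ge k_0$, and let $g_1,\ldots,g_k$ be independent, uniformly random elements of $A_n$. Then a.a.s.\ all adjacency eigenvalues of the Cayley graph of $A_n$ with respect to $g_1^{\pm1},\ldots,g_k^{\pm1}$, apart from one eigenvalue $2k$, have absolute value at most $2k(1-\epsilon_0)$. In particular, the diameter and the mixing time of this graph are a.a.s.\ of order $n\log n$.
\end{corollary}

The eigenvalue bound is inherited by the Schreier graphs of all transitive actions of $A_n$ at once, for example by the actions on $t$-tuples and on $t$-element sets for every $t\le n-2$. For a general base graph we obtain the following.

\begin{theorem}\label{th_covers}
Let $B$ be a connected graph with $\ord(B)\ge k_0$. There is an $\epsilon_B>0$ such that in the permutation model, a.a.s.
$$
\|A_\pi\|\le\lambda_1(B)-\epsilon_B
$$
for every irreducible $\pi$ with $\dim\pi>1$.
\end{theorem}

This bounds all eigenvalues of the Galois closure except for the $2|V_B|$ eigenvalues of the double cover given by the sign. That exception is necessary, since with probability $2^{-|E_B|}$ all the $\sigma(e)$ are even.

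\section{Theorems From the Literature}\label{se_lit}

We use the branching rule, and the fact that for $n\ge5$ an irreducible representation of $S_n$ has dimension $1$ or at least $n-1$. We also use Kesten's theorem \cite{Kes} that the simple random walk on the free group of rank two has spectral radius $\sqrt3/2$. Beyond this we need three results.

\begin{theorem}[Larsen--Shalev \cite{LaS}]\label{th_LS}
Let $\chi$ be an irreducible character of $S_n$, let $g\in S_n$, and let $f=\max(\fix(g),1)$. Then
$$
|\chi(g)|\le\chi(1)^{1-\frac{\log(n/f)}{2\log n}+o(1)},
$$
where $o(1)\to0$ as $n\to\infty$, uniformly in $\chi$ and $g$.
\end{theorem}

\begin{theorem}[Liebeck--Shalev \cite{LiS}]\label{th_zeta}
The sum of $(\dim\pi)^{-2}$ over the irreducible representations of $S_n$ with $\dim\pi>1$ tends to $0$ as $n\to\infty$.
\end{theorem}

\begin{theorem}[Ahlswede--Winter \cite{AW}]\label{th_AW}
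If $Y_1,\ldots,Y_J$ are independent, bounded, random Hermitian $D\times D$ matrices, then
$$
\EE\Trace e^{Y_1+\cdots+Y_J}\le D\prod_{i=1}^J\|\EE e^{Y_i}\| .
$$
\end{theorem}

\section{Small Sets and Theorem~\ref{th_main}}\label{se_strategy}

This section divides the proof of Theorem~\ref{th_main} into independent parts.

\subsection{From Flatness to a Gap}

A flat list has few large eigenvalues in each representation. A bounded number of independent copies of the list removes the rest.

\begin{theorem}\label{th_flat}
Let $k,\beta$ be constants and let $\tau=\tau(n)\in[n]$. Suppose that a random list of length $k$ is a.a.s.\ $(t,\beta)$-flat for all $t\le\tau$. Then a random list of length $k\lceil120/\beta\rceil$ a.a.s.\ has a gap on every irreducible $\pi$ with $1<\dim\pi\le n^\tau$.
\end{theorem}

For short tuples, flatness follows from a classical trace computation.

\begin{corollary}\label{co_mixing}
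There is an absolute constant $k$ such that a random list of length $k$ is a.a.s.\ mixing.
\end{corollary}

\subsection{Two Ways to Gain Expansion}

For long tuples we deduce flatness from the expansion of small sets. We need expansion of subsets of $X_t$ up to size $n^{\beta t}$. The next theorem is the heart of this article; it gives what we need when $t$ is proportional to $n$.

\begin{theorem}\label{th_compare}
For each $k$ there is an $\epsilon>0$ with the following property. Let $\y$ be a mixing list of length $k$, let $n^{9/10}\le t\le n$, and let $x\in S_n$ be uniformly random. Then with probability at least $1-n^{-1/20}$ the list $(\y,x)$ is $(t,L,\epsilon)$-expanding, where
$$
L=\frac{t^2\log n}{2000\,n}.
$$
\end{theorem}

For smaller $t$ this value of $L$ falls short by a factor of order $n/t$. The next theorem makes up such a factor at the price of one more generator.

\begin{theorem}\label{th_amplify}
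For all $k,\beta,\epsilon$ there are $\alpha,\beta',\epsilon'\in(0,1]$ with the following property. Let $t,m,K$ be positive integers with
\begin{equation}\label{eq_conditions}
t\ge t_*,\qquad m\le t^{1/5},\qquad K\le\alpha\log n,\qquad 16\,(32m)^{1/K}mt\le n .
\end{equation}
Let $\y$ be a mixing list of length $k$ that is $(t,\beta t(\log n)/m,\epsilon)$-expanding, and let $x\in S_n$ be uniformly random. Then with probability at least $1-n^{-2}$ the list $(\y,x)$ is $(4t,\beta't(\log n)/K,\epsilon')$-expanding.
\end{theorem}

\subsection{The Expansion Theorem for Small Sets}

One application of Theorem~\ref{th_compare} and a bounded number of applications of Theorem~\ref{th_amplify} cover all values of $t$.

\begin{theorem}\label{th_small}
There are absolute constants $k,\beta,\epsilon$ such that a random list of length $k$ is a.a.s.\ $(t,\beta t\log n,\epsilon)$-expanding for all $t\in[n]$.
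\end{theorem}

\section{Lemmas on Walks and Boundaries}\label{se_lemmas}

In this section $\y$ is a list of length $k$.

\subsection{Expanding Lists}

\begin{lemma}\label{le_monotone}
If $\y$ is $(t,L,\epsilon)$-expanding and $t\le t'\le n$, then $\y$ is $(t',L,\epsilon)$-expanding.
\end{lemma}
\begin{proof}
Let $F\subset X_{t'}$ with $|F|\le e^L$. For $T\in X_t$, let $f(T)$ be the number of elements of $F$ that begin with $T$. Then $\|y_if-f\|_1\le2|y_iF\setminus F|$, and the support of $f$ has size at most $e^L$. By \eqref{eq_coarea}, $2\partial_\y F\ge2\epsilon\|f\|_1=2\epsilon|F|$.
\end{proof}

The next lemma is the standard spectral profile argument; see \cite{GMT}.

\begin{lemma}\label{le_heat}
If $\y$ is $(t,L,\epsilon)$-expanding, then every entry of $M^R$ on $\ell^2(X_t)$ is at most $2e^{-\kappa\min(R,L)}$, where $\kappa=\epsilon^2/(16k^2)$.
\end{lemma}
\begin{proof}
Let $f\ge0$ have support of size at most $e^L$. Applying \eqref{eq_coarea} to $f^2$, and then the Cauchy--Schwarz inequality and \eqref{eq_energy}, we get
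$$
2\epsilon\|f\|^2\le2\|f\|\sum_i\|y_if-f\|\le4k\|f\|\,\langle(I-M)f,f\rangle^{1/2}.
$$
Thus $\langle(I-M)f,f\rangle\ge4\kappa\|f\|^2$.

Let $p$ be a probability vector with $\|p\|^2\ge4e^{-L}$, and put $f=\max(p-\|p\|^2/4,0)$. The support of $f$ has size at most $e^L$, and $\|f\|^2\ge\|p\|^2/2$. Passing from $p$ to $f$ does not increase \eqref{eq_energy}, so
$$
\|Mp\|^2\le\langle Mp,p\rangle\le(1-2\kappa)\|p\|^2 .
$$
Since $M$ is a contraction, every column of $M^R$ has squared norm at most $\max(4e^{-L},e^{-2\kappa R})$.
\end{proof}

\subsection{Mixing Lists}

For $l\ge1$ we put
$$
R_l=\lceil44\,kl\log n\rceil .
$$

\begin{lemma}\label{le_mixing}
Let $\y$ be mixing and let $l\le t_*$.
\begin{enumerate}
\item Consider an event that depends only on the images under $u$ of at most $l$ given points, or only on their preimages. Its probability for $u\sim\mu^{R_l}$ is within a factor $1\pm n^{-10}$ of its probability for uniform $u\in S_n$.
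\item The list $\y$ is $(l,\frac12l\log n,\frac14)$-expanding.
\end{enumerate}
\end{lemma}
\begin{proof}
The representation $\ell^2(X_l)$ has dimension at most $n^{t_*}$. It contains the trivial representation once and does not contain the sign. Hence $\y$ has a gap on the functions of mean zero, and on these $\|M\|\le1-1/(4k)$. So each entry of $M^{R_l}$ is within $n^{-11l}$ of $1/|X_l|$, which gives (1).

If $F\subset X_l$ and $|F|\le n^{l/2}\le|X_l|/2$, then the component of $1_F$ of mean zero has squared norm at least $|F|/2$. Therefore $2\partial_\y F=\sum_i\|y_i1_F-1_F\|^2\ge|F|/2$, which gives (2).
\end{proof}

\subsection{Rarely Visited Subsets}

A set of small boundary may be tiny compared with $\Omega$. Even so, it resembles the uniform distribution in one respect: little of it lies in any set that the walk is exponentially unlikely to hit.

\begin{lemma}\label{le_rare}
Let $\Omega$ be a finite $S_n$-set and let $Z\subset F\subset\Omega$. Suppose that $\langle M^R1_Z,1_Z\rangle\le2e^{-\kappa R}|Z|$ for some $R\ge1$ and $\kappa\in(0,1]$. Then
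$$
|Z|\le\frac8\kappa\,\partial_\y F+4e^{-\kappa R/2}|F| .
$$
\end{lemma}
\begin{proof}
Let $P$ be the spectral projection of $M$ for the interval $[e^{-\kappa/2},1]$. Since $M\ge0$ and $1-e^{-\kappa/2}\ge\kappa/4$, we have
$$
\|P1_Z\|^2\le2e^{-\kappa R/2}|Z|,\qquad\|(I-P)1_F\|^2\le\frac4\kappa\,\partial_\y F .
$$
Also
$$
|Z|=\langle1_Z,1_F\rangle\le\|P1_Z\|\,|F|^{1/2}+|Z|^{1/2}\,\|(I-P)1_F\| .
$$
Substitute the two bounds, divide by $|Z|^{1/2}$, and square.
\end{proof}

\section{Proof of Theorem~\ref{th_flat} and Corollary~\ref{co_mixing}}\label{se_flat}

\subsection{The Number of Large Eigenvalues}

\begin{lemma}\label{le_rank}
Let $\pi$ be irreducible of dimension $D>1$, and let $t=\lceil\log D/(4\log n)\rceil$. If $\y$ is $(t,\beta)$-flat, then $\pi(\mu_\y)$ has at most $D^{1-\beta/20}$ eigenvalues in $[e^{-\beta/100},1]$.
\end{lemma}
\begin{proof}
We have $n-1\le D\le n^{n/2}$ and $n^{t-1}<D^{1/4}\le n^t$. Hence $t-1\le n/8$, and $R=\lceil t\log n\rceil$ is at most $3\log D$. Let $\chi$ be the character of $\pi$, let $u\sim\mu^R$, and put $f=\fix(u)$. We distinguish three cases.

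If $f<t$, then $u$ is an element without fixed points of a subgroup $S_{n-f}$. By the branching rule, the restriction of $\pi$ to this subgroup has at most $n^f\le D^{1/4}$ irreducible summands. Theorem~\ref{th_LS}, applied to each of them, gives $|\chi(u)|\le D^{1/4}D^{3/5}=D^{17/20}$.

If $f\le n^{1-\beta/2}$, then Theorem~\ref{th_LS} gives $|\chi(u)|\le D^{1-\beta/5}$.

In the remaining case $u$ fixes $(f)_t\ge(f/e)^t\ge(n^{1-\beta/2}/e)^t$ elements of $X_t$. By flatness and Markov's inequality, this case has probability at most $(en^{-\beta/2})^t\le n^{-\beta t/3}\le D^{-\beta/12}$.

It follows that $\Trace\pi(\mu)^R=\EE\chi(u)\le2D^{1-\beta/12}$. All eigenvalues of $\pi(\mu)$ are nonnegative, and each one in $[e^{-\beta/100},1]$ contributes at least $D^{-3\beta/100}$ to this trace. The lemma follows, since $1/12-3/100>1/20$.
\end{proof}

\subsection{Conclusion of the Proofs}

\begin{proof}[Proof of Theorem~\ref{th_flat}]
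Split the list into $J=\lceil120/\beta\rceil$ independent lists $\y^1,\ldots,\y^J$ of length $k$. Let $\pi$ be irreducible of dimension $D$, with $1<D\le n^\tau$. Let $P_i$ be the spectral projection of $\pi(\mu_{\y^i})$ for $[e^{-\beta/100},1]$. Put $P_i'=P_i$ if $P_i$ has rank at most $D^{1-\beta/20}$, and $P_i'=0$ otherwise. By Lemma~\ref{le_rank}, a.a.s.\ $P_i'=P_i$ for all $i$ and all such $\pi$.

The law of $\y^i$ is invariant under conjugation, so by Schur's lemma $\EE P_i'=\theta I$, where $\theta\le D^{-\beta/20}$. Define $\lambda$ by $e^\lambda=D^{\beta/20}$. Then $\|\EE e^{\lambda P_i'}\|\le2$, and Theorem~\ref{th_AW} gives
$$
\Prob\bigl[\,\|P_1'+\cdots+P_J'\|\ge J/2\,\bigr]\le2^JDe^{-\lambda J/2}\le2^JD^{-2}.
$$
By Theorem~\ref{th_zeta}, a.a.s.\ $\|P_1+\cdots+P_J\|\le J/2$ for all the $\pi$ in question. In that case \eqref{eq_energy} shows that, for a unit vector $v$, the sum of $\|\pi(y)v-v\|^2$ over the whole list is at least
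$$
4k\bigl(1-e^{-\beta/100}\bigr)\sum_{i=1}^J\langle(I-P_i)v,v\rangle\ge4k\cdot\frac\beta{200}\cdot\frac J2\ge1 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co_mixing}]
Consider a random list $(y_1,y_2)$. Let $t\le t_*$ and $R=\lceil t\log n\rceil$. By Kesten's theorem, the word that defines $u\sim\mu^R$ is trivial in the free group with probability at most $((2+\sqrt3)/4)^R\le n^{-t/15}$.

Fix a nontrivial reduced word $w$ of length at most $R$, and fix $T\in X_t$. Follow $w$ from each entry of $T$, revealing values of $y_1^{\pm1},y_2^{\pm1}$ as they are needed. Call a revealed value a \emph{coincidence} if it is an entry of $T$ or has been visited before. At most $tR$ values are revealed, and each is a coincidence with conditional probability at most $3tR/n$.

The visited points and the revealed values are the vertices and edges of a graph. If $wT=T$, then no component of this graph is a tree, so it has at least as many edges as vertices. Each edge that is not a coincidence adds a vertex to the initial $t$, so there are at least $t$ coincidences. Hence
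$$
\Prob[wT=T]\le\binom{tR}{t}\Bigl(\frac{3tR}n\Bigr)^t\le\Bigl(\frac{3etR^2}n\Bigr)^t\le n^{-t/2}.
$$
The expected trace of $M^R$ on $\ell^2(X_t)$ is therefore at most $2n^{(1-1/15)t}$. By Markov's inequality, a.a.s.\ the list is $(t,1/30)$-flat for all $t\le t_*$. Now apply Theorem~\ref{th_flat}.
\end{proof}

\section{Proof of Theorem~\ref{th_compare}}\label{se_compare}

Let $\y,k,t,L$ be as in the theorem, and put
$$
j=\lceil n^{1/20}\rceil,\qquad s=\lceil8jn^2/t^2\rceil,\qquad q=n^{1/5},\qquad\kappa=\frac1{4000k},\qquad\epsilon=\frac\kappa{2000}.
$$
Note that $2j\le t_*$ and $s\le9jn^2/t^2\le10n^{1/4}$. We will prove the following statement, which involves no randomness.

\begin{lemma}\label{le_two}
If $x,x'\in S_n$ and $|\supp(x^{-1}x')|=s$, then at least one of $(\y,x)$ and $(\y,x')$ is $(t,L,\epsilon)$-expanding.
\end{lemma}

This implies the theorem. Indeed, every nontrivial element of the group generated by an $s$-cycle moves exactly $s$ points. So each left coset of this group contains at most one $x$ for which $(\y,x)$ is not $(t,L,\epsilon)$-expanding, and such $x$ have probability at most $1/s\le n^{-1/20}$.

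For the rest of this section, suppose that Lemma~\ref{le_two} fails. Then there are nonempty sets $F,F'\subset X_t$, of size at most $e^L$, with
$$
\partial_{(\y,x)}F<\epsilon|F|,\qquad\partial_{(\y,x')}F'<\epsilon|F'| .
$$

\subsection{Patterns}

Let $S_n$ act diagonally on $\Omega=X_t\times X_t$, and define a permutation of $\Omega$ by $\theta(T,T')=(xT,x'T')$. The set $\cF=F\times F'$ satisfies
\begin{equation}\label{eq_product}
\partial_\y\cF+|\theta\cF\setminus\cF|\le2\epsilon|\cF| .
\end{equation}
The \emph{pattern} of $\xi=(T,T')\in\Omega$ is the partial matching
$$
\rho(\xi)=\{(a,b)\in[t]^2:T_a=T_b'\}.
$$
It is invariant under the diagonal action. On the other hand,
\begin{equation}\label{eq_pattern_move}
\rho(\theta^{\pm1}\xi)=\{(a,b):T_a=z_\pm T_b'\},\qquad z_+=x^{-1}x',\quad z_-=xx'^{-1},
\end{equation}
and both $z_+$ and $z_-$ move exactly $s$ points. Let $\cF_\rho$ be the set of elements of $\cF$ with pattern $\rho$.

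\begin{lemma}\label{le_core}
There is a nonempty set $\cR$ of patterns such that for each $\rho\in\cR$,
\begin{enumerate}
\item $\cF_\rho\ne\emptyset$ and $\partial_\y\cF_\rho\le20\epsilon|\cF_\rho|$; and
\item for one of the two signs, at least $|\cF_\rho|/4$ elements $\xi\in\cF_\rho$ have $\rho(\theta^{\pm1}\xi)\in\cR$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $(\xi,\theta\xi)$ an \emph{arc} if both of its ends lie in $\cF$. By \eqref{eq_product} there are at least $(1-2\epsilon)|\cF|$ arcs. Since $\y$ preserves patterns, $\partial_\y\cF=\sum_\rho\partial_\y\cF_\rho$. Hence the sets $\cF_\rho$ that violate (1) have total size at most $|\cF|/10$. Deleting them destroys at most $|\cF|/5$ arcs.

Now, as long as some remaining pattern violates (2) with respect to the set of remaining patterns, delete its $\cF_\rho$. This destroys at most $|\cF_\rho|/2$ of the remaining arcs. In all, at most $7|\cF|/10$ arcs are destroyed, so some pattern survives.
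\end{proof}

\subsection{A Potential}

By (1) we have $|\cR|\le|\cF|\le e^{2L}$. For $Q\subset[t]^2$ define
$$
W(Q)=\sum_{\rho^*\in\cR}q^{|Q\cap\rho^*|-|Q|/2}.
$$
Among all $Q$ that are contained in some element of $\cR$, fix one that minimizes $W$, and fix $\rho\in\cR$ with $Q\subset\rho$. We will use a typical arc at $\cF_\rho$ to lower $W$ further.

Since $q^{|Q|/2}\le W(Q)\le W(\emptyset)\le e^{2L}$, we have
\begin{equation}\label{eq_Q_small}
|Q|\le\frac{t^2}{100\,n}.
\end{equation}
Fix the sign given by Lemma~\ref{le_core}(2) for $\rho$, and let $z=z_\pm$ accordingly. Let $\Omega_\rho$ be the $S_n$-set of all elements of $\Omega$ with pattern $\rho$. For $\xi=(T,T')\in\Omega_\rho$ put
\begin{align*}
\Lost(\xi)&=\{(a,b)\in Q:T_b'\in\supp(z)\},\\
\New(\xi)&=\{(a,b)\in[t]^2\setminus\rho:T_a=zT_b'\}.
\end{align*}
Let $N(\xi)$ consist of the lexicographically first $j$ elements of $\New(\xi)$, or of all of them if there are fewer. By \eqref{eq_pattern_move}, the pattern of $\theta^{\pm1}\xi$ contains
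$$
Q(\xi)=\bigl(Q\setminus\Lost(\xi)\bigr)\cup N(\xi),
$$
and this union is disjoint. Finally, put
$$
Y(\xi)=\sum_{\rho^*\in\cR}q^{|Q\cap\rho^*|-|Q|/2}\,q^{|N(\xi)\cap\rho^*|},
$$
and define two exceptional subsets of $\Omega_\rho$:
\begin{align*}
E_1&=\{\xi:|\New(\xi)|<j\ \text{ or }\ |\Lost(\xi)|>j/2\},\\
E_2&=\{\xi:Y(\xi)\ge q^{j/4}W(Q)\}.
\end{align*}
If $\xi\notin E_1\cup E_2$, then $|Q(\xi)|\ge|Q|+j/2$, and therefore
\begin{equation}\label{eq_decrease}
W(Q(\xi))\le q^{-j/4}Y(\xi)<W(Q).
\end{equation}

\subsection{The Exceptional Sets Are Rarely Visited}

\begin{lemma}\label{le_E1}
For every $\xi\in\Omega_\rho$ and $u\sim\mu^{R_4}$ we have $\Prob[u\xi\in E_1]\le e^{-\kappa R_4}$.
\end{lemma}
\begin{proof}
Write $\xi=(T,T')$. We apply Chebyshev's inequality to two sums of at most $n$ indicators. By Lemma~\ref{le_mixing}, their first two moments differ by $O(n^{-8})$ from those for uniform $u$, so we may compute these moments with uniform $u$.

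Choose $V\subset\supp(z)$ with $|V|\ge s/3$ such that the pairs $\{v,zv\}$, $v\in V$, are disjoint. Then $|\New(u\xi)|$ is at least the number, $U$, of $v\in V$ with $u^{-1}v\in T'$ and $u^{-1}zv\in T$. Each $v$ is counted with probability $p=(t^2-|\rho|)/(n)_2\ge t(t-1)/n^2$. Two given elements of $V$ are both counted with probability at most $(t^2-|\rho|)^2/(n)_4=(1+O(1/n))p^2$. So $U$ has mean at least $2j$ and variance $O(\EE U)$, and $\Prob[U<j]=O(1/j)$.

The number $|\Lost(u\xi)|$ counts how many of $|Q|$ given points are sent into $\supp(z)$. By \eqref{eq_Q_small} its mean is $|Q|s/n\le j/10$, and its variance is at most its mean. So it exceeds $j/2$ with probability $O(1/j)$.

Thus $\Prob[u\xi\in E_1]=O(n^{-1/20})$, while $\kappa R_4\le0.045\log n$.
\end{proof}

\begin{lemma}\label{le_E2}
For every $\xi\in\Omega_\rho$ and $u\sim\mu^{R_{2j}}$ we have $\Prob[u\xi\in E_2]\le e^{-\kappa R_{2j}}$.
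\end{lemma}
\begin{proof}
Write $\xi=(T,T')$ and fix $\rho^*\in\cR$. Each $(a,b)\in\rho^*\setminus\rho$ determines a pair $\{T_a,T_b'\}$ of distinct points. Since $\rho^*$ is a partial matching, each of these pairs meets at most two others. Call $I\subset\rho^*\setminus\rho$ \emph{separated} if its pairs are disjoint. Every subset of $\rho^*\setminus\rho$ has a separated subset of at least one third its size, so
$$
q^{|N(u\xi)\cap\rho^*|}\le\sum_{I\text{ separated},\ |I|\le j}q^{3|I|}\,1_{\{I\subset\New(u\xi)\}} .
$$
Let $I$ be separated and of size $i\le j$. The event $I\subset\New(u\xi)$ says that $uT_a=zuT_b'$ for all $(a,b)\in I$. It depends on the images of $2i$ distinct points, and it forces $uT_b'\in\supp(z)$. By Lemma~\ref{le_mixing} its probability is at most $2s^i/(n)_{2i}\le2(4s/n^2)^i$. There are at most $n^i$ such sets $I$, and $q^3s/n\le10n^{-3/20}$. Hence
$$
\EE\,q^{|N(u\xi)\cap\rho^*|}\le2\sum_{i\ge0}(4q^3s/n)^i\le4 .
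$$
It follows that $\EE\,Y(u\xi)\le4W(Q)$. By Markov's inequality $\Prob[u\xi\in E_2]\le4n^{-j/20}$, while $\kappa R_{2j}\le0.023\,j\log n$.
\end{proof}

\subsection{Conclusion of the Proof}

\begin{proof}[Proof of Lemma~\ref{le_two}]
For $i=1,2$, apply Lemma~\ref{le_rare} to the subset $Z=E_i\cap\cF_\rho$ of $\cF_\rho$. Its hypothesis holds by Lemma~\ref{le_E1} or Lemma~\ref{le_E2}, because $\langle M^R1_Z,1_Z\rangle=\sum_{\xi\in Z}\Prob[u\xi\in Z]$. In view of Lemma~\ref{le_core}(1), we get
$$
|E_i\cap\cF_\rho|\le\bigl(160\epsilon/\kappa+o(1)\bigr)|\cF_\rho|\le|\cF_\rho|/10 .
$$
By Lemma~\ref{le_core}(2), some $\xi\in\cF_\rho\setminus(E_1\cup E_2)$ therefore has $\rho(\theta^{\pm1}\xi)\in\cR$. Then $Q(\xi)$ is contained in an element of $\cR$, and \eqref{eq_decrease} contradicts the choice of $Q$.
\end{proof}

\section{Proof of Theorem~\ref{th_amplify}}\label{se_amplify}

Let $\y,t,m,K$ be as in the theorem. In this section we put
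$$
\kappa=\frac{\epsilon^2}{16k^2},\qquad\eta=\min\Bigl(\frac{\kappa\beta}4,\frac1{200}\Bigr),\qquad\delta=\min\Bigl(\frac\eta8,\frac1{2000k}\Bigr),
$$
and we prove the theorem with
$$
\alpha=\frac{\kappa\beta}{16},\qquad\beta'=\frac\eta3,\qquad\epsilon'=\frac\delta{40(2k+1)} .
$$
We also put
$$
H=\frac{t\log n}K,\qquad R=\Bigl\lfloor\frac{\beta H}m\Bigr\rfloor,\qquad\Lambda=(32m)^{1/K}.
$$
By \eqref{eq_conditions} we have $H\ge t/\alpha$, $R\ge t^{4/5}$, and $\beta H/2\le mR\le H$.

Let $\uu=(u_1,\ldots,u_m)$ and $\uu'=(u_1',\ldots,u_m')$ consist of independent samples of $\mu_\y^{R+R_2}$, which are also independent of $x$. Put $\hat u_i=u_i$ for odd $i$, and $\hat u_i=x^{-1}u_ix$ for even $i$. The \emph{$\uu$-trajectory} of a point $a\in[n]$ is the sequence $a_0,\ldots,a_m$ given by $a_0=a$ and $a_i=\hat u_ia_{i-1}$; the $\uu'$-trajectory is defined in the same way.

We first show that the two trajectories rarely part and then meet again for many points. We then show that a small set of small boundary would force them to do so.

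\subsection{Trajectories That Part and Meet Again}

\begin{definition}\label{de_reunion}
A \emph{reunion} for $(\uu,\uu',x)$ is a set $A$ of $t$ points such that
\begin{enumerate}
\item for each $a\in A$, neither trajectory of $a$ visits a point twice;
\item each point of $[n]$ lies on at most $K$ of the $\uu$-trajectories of elements of $A$, and on at most $K$ of their $\uu'$-trajectories; and
\item for each $a\in A$, the two trajectories of $a$ are different but end at the same point.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le_reunion}
For fixed $\uu,\uu'$ and uniformly random $x$, a reunion exists with probability at most $e^{-H/100}$.
\end{lemma}
\begin{proof}
View $x$ as a perfect matching between a left and a right copy of $[n]$, and identify a point $v$ with the edge $(v,xv)$. By the \emph{$i$-end} of an edge we mean its left end if $i$ is odd, and its right end if $i$ is even. A $\uu$-trajectory is then a sequence of edges $e_0,\ldots,e_m$ in which $u_i$ takes the $i$-end of $e_{i-1}$ to the $i$-end of $e_i$.

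Let $A$ be a reunion, and let $a\in A$ have trajectories $(e_i)$ and $(e_i')$. Let $i_0\ge1$ be the first index at which they differ. Let $i$ be the least index greater than $i_0$ for which
$$
e_i\in\{e_0',\ldots,e_i'\}\quad\text{or}\quad e_i'\in\{e_0,\ldots,e_i\};
$$
it exists because $e_m=e_m'$. Suppose that $e_i=e_l'$ with $l\le i$; the other case is symmetric. Put
$$
f(a)=e_{i-1},\qquad\cD(a)=\{e_0,\ldots,e_{i-2},e_0',\ldots,e_{i-1}'\}.
$$
We call the triple consisting of the case, $i$ and $l$ the \emph{label} of $a$. There are at most $4m^2$ labels.

We have $f(a)\notin\cD(a)$. If $i-1>i_0$, this follows from (1) and the minimality of $i$. If $i-1=i_0$, it follows from (1) and the definition of $i_0$. Nevertheless, the label and the edges listed in $\cD(a)$ determine both ends of $f(a)$. Its $(i-1)$-end is determined by $e_{i-2}$. Its $i$-end is the preimage under $u_i$ of the $i$-end of $e_l'$, which is known if $l<i$ and is determined by $e_{i-1}'$ if $l=i$.

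Draw an arrow from $a$ to $b\in A\setminus\{a\}$ if $f(a)$ lies on a trajectory of $b$. By (2), all outdegrees are at most $2K-1$, so the underlying graph can be properly coloured with $4K$ colours. Hence there is a set $A'\subset A$ of size $r=\lceil t/(4K)\rceil$ that spans no arrow. The edges $f(a)$, $a\in A'$, are distinct and lie outside $\bigcup_{b\in A'}\cD(b)$.

Now fix a set $A'$ of $r$ points and a label for each of them. Reveal the edges of the sets $\cD(a)$ by following the trajectories. This reveals at most $2mr$ edges and determines $r$ pairs $f(a)$. If $A'$ and its labels arise from a reunion as above, then these pairs are $r$ further edges of $x$. This has conditional probability at most $1/(n-2mr)_r\le(2/n)^r$. So the probability that a reunion exists is at most
$$
\binom nr(4m^2)^r\Bigl(\frac2n\Bigr)^r\le\Bigl(\frac{8em^2}r\Bigr)^r\le t^{-r/2}\le e^{-H/100},
$$
where we have used $m\le t^{1/5}$, $K\le\log n$ and $t\ge t_*$.
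\end{proof}

By Markov's inequality, with probability at least $1-e^{-H/200}\ge1-n^{-2}$ the permutation $x$ satisfies
\begin{equation}\label{eq_good_x}
\Prob_{\uu,\uu'}[\text{a reunion exists}]\le e^{-H/200}\le e^{-\eta H}.
\end{equation}
From now on we fix such an $x$, and a nonempty set $F\subset X_{4t}$ with $\partial_{(\y,x)}F<\epsilon'|F|$. We must show that $|F|>e^{\beta'H}$.

\subsection{Walks That Return to $F$}

\begin{lemma}\label{le_return}
There is a nonempty set $F^*\subset F$ with the following property. For each $T\in F^*$, each $\ell\in\{R,R_2\}$, and $u\sim\mu_\y^\ell$, both of the events $uT\in F^*$ and $x^{-1}uxT\in F^*$ have probability at least $e^{-\delta\ell}$.
\end{lemma}
\begin{proof}
The set $F$ has boundary at most $(2k+1)\epsilon'|F|$ for each of the lists $\y$ and $x^{-1}\y x$. Start from $F$, and repeatedly delete an element that violates one of the four conditions with respect to the current set. Let $Z$ be the set of elements deleted on account of a given condition, and let $M^\ell$ be the corresponding matrix. This matrix is symmetric, so charging each pair of elements of $Z$ to the one deleted first gives $\langle M^\ell1_Z,1_Z\rangle\le2e^{-\delta\ell}|Z|$. By Lemma~\ref{le_rare}, $|Z|\le(1/5+o(1))|F|$. Hence some element is never deleted.
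\end{proof}

Fix $T^0\in F^*$, and put $T^i=\hat u_iT^{i-1}$. Let $c_i(v)$ be the number of indices $l$ with $0\le l<i$ and $v\in T^l$. Call an entry $a$ of $T^0$ \emph{clean} for $\uu$ if its trajectory $a_0,\ldots,a_m$ visits no point twice and has $c_i(a_i)<K$ for all $i$. Each point lies on the trajectories of at most $K$ clean entries, because visits to it occur at distinct times.

\begin{lemma}\label{le_clean}
With probability at least $e^{-2\delta H}$, we have $T^m\in F$ and all but at most $t$ entries of $T^0$ are clean for $\uu$.
\end{lemma}
\begin{proof}
Let $\phi_i(v)=\Lambda^{\min(c_i(v),K)}$, so that $1\le\phi_i\le32m$, and let $\bar\phi_i$ be the average of $\phi_i$ over $[n]$. Say that step $i\in[m]$ \emph{succeeds} if $T^i\in F^*$ and
\begin{enumerate}
\item[(a)] $\sum_{v\in T^i}\phi_i(v)\le8t\bar\phi_i$; and
\item[(b)] at most $t/(2m)$ entries $a$ of $T^0$ have $a_i\in\{a_0,\ldots,a_{i-1}\}$.
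\end{enumerate}

Condition on $u_1,\ldots,u_{i-1}$, and assume that $T^{i-1}\in F^*$. Regard $u_i$ as $R$ moves followed by $R_2$ moves. With probability at least $e^{-\delta R}$, the first $R$ moves end in $F^*$. Condition on any such outcome. The last $R_2$ moves end in $F^*$ with probability at least $e^{-\delta R_2}\ge n^{-1/20}$.

For a uniformly random $T^i$, the sum in (a) has mean $4t\bar\phi_i$ and variance at most $128mt\bar\phi_i$, and the number in (b) has mean at most $4tm/n\le1$. By Lemma~\ref{le_mixing}, after the last $R_2$ moves these moments are the same up to $O(n^{-1})$. The inequalities of Chebyshev and Markov show that (a) or (b) fails with probability $O(m/t)=O(n^{-2/25})$. So step $i$ succeeds with conditional probability at least $\frac12e^{-\delta R}n^{-1/20}\ge e^{-2\delta R}$, and all steps succeed with probability at least $e^{-2\delta H}$.

Suppose that all steps succeed. We have $\phi_0=1$, so (a) also holds for $i=0$. By (a),
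$$
\bar\phi_{i+1}\le\bar\phi_i+\frac\Lambda n\sum_{v\in T^i}\phi_i(v)\le\Bigl(1+\frac{8\Lambda t}n\Bigr)\bar\phi_i .
$$
The last inequality of \eqref{eq_conditions} now gives $\bar\phi_i\le e^{1/2}<2$ for $i\le m$. By (a) again, at most $16t/(32m)=t/(2m)$ entries $v$ of $T^i$ have $c_i(v)\ge K$. Together with (b), this shows that each step spoils at most $t/m$ entries.
\end{proof}

\subsection{Conclusion of the Proof}

\begin{proof}[Proof of Theorem~\ref{th_amplify}]
Let $\mathcal E$ be the event that the conclusion of Lemma~\ref{le_clean} holds for both $\uu$ and $\uu'$, with the same final tuple. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_collision}
\Prob[\mathcal E]\ge e^{-4\delta H}/|F|\ge e^{-\eta H/2}/|F| .
\end{equation}
On $\mathcal E$, at least $2t$ entries of $T^0$ are clean for both sequences, and the two trajectories of each entry end at the same point. So either $t$ of these entries form a reunion, or $t$ of them have identical $\uu$- and $\uu'$-trajectories.

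Consider the second alternative for a fixed choice of $t$ entries. It requires, for each $i$, that $u_i$ and $u_i'$ agree on an element of $X_t$ that is determined by $x$ and the earlier steps. Since $R\le\beta t(\log n)/m$, Lemma~\ref{le_heat} bounds the conditional probability of this by $2e^{-\kappa R}$. So the second alternative has probability at most
$$
2^{4t}(2e^{-\kappa R})^m\le e^{4t-\kappa\beta H/2}\le e^{-\kappa\beta H/4}\le e^{-\eta H},
$$
because $4t\le4\alpha H=\kappa\beta H/4$. Together with \eqref{eq_good_x}, this gives $\Prob[\mathcal E]\le2e^{-\eta H}$. Comparing with \eqref{eq_collision}, we conclude that $|F|\ge\frac12e^{\eta H/2}>e^{\beta'H}$.
\end{proof}

\section{Proof of Theorem~\ref{th_small}}\label{se_small}

We start with the mixing list of Corollary~\ref{co_mixing} and append a bounded number of independent random permutations. At each stage the constants $\beta,\epsilon$ may decrease, but they remain absolute. The failure probability in Theorem~\ref{th_amplify} is at most $n^{-2}$, so one new permutation serves all values of $t$ at once.

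Say that a range of values of $t$ is \emph{covered} if, for some absolute $\beta$ and $\epsilon$, the current list is a.a.s.\ $(t,\beta t\log n,\epsilon)$-expanding for all $t$ in the range. By Lemma~\ref{le_monotone}, if $t$ is covered then so is every $t'\in[t,\min(Ct,n)]$, for any constant $C$.

\subsection{Long Tuples}

Append one permutation, and apply Theorem~\ref{th_compare} to the $O(\log n)$ powers of two in $[n^{9/10},n]$. Write $\omega=n/t$. By Lemma~\ref{le_monotone}, the list is now a.a.s.
$$
\Bigl(t,\ \frac{t\log n}{8000\,\omega},\ \epsilon\Bigr)\text{-expanding for all }t\ge2n^{9/10}.
$$
Let $\alpha$ be given by Theorem~\ref{th_amplify} for the present length and $\epsilon$, and for $\beta=10^{-6}$. Put $a=\min(\alpha/2,1/20)$. Let $\omega_0$ be a large absolute constant, and consider the $t$ with $\omega_0\le\omega\le n^a$.

Apply Theorem~\ref{th_amplify} with
$$
m=\lfloor\omega/32\rfloor\ge\omega/64,\qquad K=\lceil\log_2\omega\rceil\le2\log\omega .
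$$
The conditions \eqref{eq_conditions} hold, since $(32m)^{1/K}\le2$. The new list is a.a.s.\ $(4t,\beta't(\log n)/K,\epsilon')$-expanding for all these $t$.

Apply Theorem~\ref{th_amplify} once more, with $(4t,\lceil\log_2\omega\rceil,1)$ in place of $(t,m,K)$. The last condition of \eqref{eq_conditions} now reads $2048\lceil\log_2\omega\rceil^2\le\omega$, which holds for $\omega\ge\omega_0$; the others are clear. This covers $16t$ for all $t$ with $n^{1-a}\le t\le n/\omega_0$. Hence the range $[32n^{1-a},n]$ is covered.

\subsection{The Remaining Tuples}

The range $[1,t_*]$ is covered by Lemma~\ref{le_mixing}(2). Put $m=\lfloor n^{a/3}\rfloor$ and $K=1$. Then \eqref{eq_conditions} holds for all $t\in[t_*,n^{1-a}]$, whatever the value of the constant $\alpha$.

Suppose that $[1,\tau]$ is covered, where $\tau\ge t_*$ is an integer. For $\tau\le t\le\min(m\tau,n^{1-a})$, Lemma~\ref{le_monotone} shows that the list is $(t,\beta t(\log n)/m,\epsilon)$-expanding. By Theorem~\ref{th_amplify}, one more permutation covers $4t$ for all these $t$, and hence covers the range $[1,\min(m\tau,n^{1-a})]$.

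After at most $\lceil4/a\rceil$ such steps, $[1,n^{1-a}]$ is covered, and therefore so is $[1,32n^{1-a}]$. Since $a$ is an absolute constant, this proves Theorem~\ref{th_small}.\qed

\section{Conclusion of the Proofs of Theorems~\ref{th_main} and~\ref{th_covers}}\label{se_finish}

Let $k,\beta,\epsilon$ be as in Theorem~\ref{th_small}, and let $\kappa$ be as in Lemma~\ref{le_heat}. By that lemma, a random list of length $k$ is a.a.s.\ $(t,\kappa\beta/2)$-flat for all $t\in[n]$. Theorem~\ref{th_flat}, with $\tau=n$, now gives the following.

\begin{lemma}\label{le_gap}
There is an absolute constant $k_1$ such that a random list of length $k_1$ a.a.s.\ has a gap on every irreducible representation of $S_n$ of dimension greater than one.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th_main}]
Put $k_0=k_1+1$ and $\epsilon_0=1/(4k_0^2)$. The list $(g_1^{-1}g_2,\ldots,g_1^{-1}g_{k_0})$ is uniformly random. By Lemma~\ref{le_gap}, a.a.s.\ for every irreducible $\pi$ with $\dim\pi>1$ and every unit vector $v$,
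$$
\Bigl\|\sum_{i=1}^{k_0}\pi(g_i)v\Bigr\|^2=k_0^2-\sum_{i<l\le k_0}\|\pi(g_i)v-\pi(g_l)v\|^2\le k_0^2-1 .
$$
Thus $\|\sum_{i\le k_0}\pi(g_i)\|\le k_0(1-2\epsilon_0)$. For general $k\ge k_0$, apply this to $\lfloor k/k_0\rfloor$ disjoint blocks of $k_0$ elements. These blocks contain at least half of the $g_i$, and the theorem follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co_cayley}]
In Theorem~\ref{th_main}, condition on the event that all the $g_i$ are even. This event has probability $2^{-k}$, so the conclusion still holds a.a.s. Every nontrivial irreducible representation of $A_n$ occurs in the restriction of an irreducible representation of $S_n$ of dimension greater than one, which proves the eigenvalue bound. That bound shows that the diameter and the mixing time are $O(\log|A_n|)$. The matching lower bounds hold because at most $(2k+1)^R$ elements can be reached in $R$ steps.
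\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_covers}]
Fix a spanning tree of $B$ and a root $v_0$. The $\ord(B)+1$ edges outside the tree determine closed walks at $v_0$, and the products of the $\sigma(e)$ along these walks are independent and uniform. If one of the walks has odd length, discard it after composing its inverse with each of the other walks of odd length. In either case we obtain $k_1$ closed walks of even length whose products $y_1,\ldots,y_{k_1}$ form a random list. Assume that this list satisfies the conclusion of Lemma~\ref{le_gap}.

Let $\psi>0$ be a Perron eigenvector of $B$, and let $\pi$ be irreducible with $\dim\pi>1$. Let $f$ be a unit eigenvector of $A_\pi$ with eigenvalue $\varsigma(\lambda_1(B)-\eta)$, where $\varsigma=\pm1$, and put $h=f/\psi$. Expanding the squares shows that
$$
\eta=\frac12\sum_e\psi(e^-)\psi(e^+)\,\bigl\|h(e^+)-\varsigma\,\pi(\sigma(e))h(e^-)\bigr\|^2,
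$$
where the sum is over directed edges. So each difference in this sum has norm $O_B(\sqrt\eta)$. If $\eta$ is small in terms of $B$, it follows that $\|h(v_0)\|$ is bounded below by a positive constant depending only on $B$. Following the closed walks, which have even length, we also get
$$
\|\pi(y_i)h(v_0)-h(v_0)\|=O_B(\sqrt\eta)\qquad\text{for all }i .
$$
Since the list has a gap on $\pi$, the number $\eta$ is bounded below by a positive constant depending only on $B$.
\end{proof}

\end{document}
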